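\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\vp}{\varphi}
\newcommand{\bvp}{\bar\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\operatorname{tr}}

\title[Laplacian flow on complete manifolds]{$G_2$-Laplacian flow on complete manifolds:
existence with bounded curvature and singularities with bounded torsion}
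\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete closed $G_2$-structure with $|\Rm|\le K$ generates a Laplacian
flow for a time at least $c/K$. Nothing is assumed about the ends, the injectivity radius or the
derivatives of the curvature. We then show that the curvature cannot be replaced here by the Ricci
curvature or the torsion, even for asymptotically conical data. In fact, arbitrarily small compactly
supported perturbations of the Bryant--Salamon structure on $\Lambda^2_-S^4$ develop finite-time
singularities along which the torsion stays bounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our first result is the analogue of Shi's existence theorem \cite{Shi} for the Laplacian flow
\begin{equation}\label{flow}
\dd_t\vp=\Delta_\vp\vp,\qquad d\vp=0,\qquad \vp(0)=\vp_0 .
\end{equation}
All structures are smooth, and a $G_2$-structure is called complete if its metric is complete.

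\begin{thm}\label{main}
There are absolute constants $c,C>0$ with the following property. Let $\vp_0$ be a complete closed
$G_2$-structure on $M^7$ with $|\Rm|\le K$. Then \eqref{flow} has a unique maximal solution
$\vp(t)$, $t\in[0,T)$, among solutions whose curvature is bounded on compact time intervals.
It is complete, and
\[
T>c/K,\qquad |\Rm|\le CK\ \text{ on }M\times[0,c/K].
\]
If $T<\infty$, then $\sup_M|\Rm|(t)\ge c/(T-t)$.
\end{thm}

This extends the theorem of Khan \cite{Khan} from asymptotically conical (AC) data to all complete
data of bounded curvature. The uniqueness assertion is due to Khan; the existence is new. It follows
from a stronger statement, in which $\vp_0$ may have unbounded curvature and torsion.

\begin{thm}\label{rough}
There are absolute constants $\ve_0,c,C,C_j>0$ with the following property. Let $\sigma$ be a complete
$G_2$-structure on $M$, not necessarily closed, with $|\Rm_\sigma|+|\nabla\sigma|^2\le K$. Let $\vp_0$ be
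a closed $3$-form with $|\vp_0-\sigma|_\sigma\le\ve_0$. Then \eqref{flow} has a complete solution, smooth
on $M\times[0,c/K]$, with
\[
|\nabla^j\Rm|\le C_jt^{-1-j/2}\qquad(j\ge0).
\]
If $\vp_0$ has bounded curvature, this solution also satisfies $|\Rm|\le C(K+\sup_M|\Rm_{\vp_0}|)$.
\end{thm}

Torsion-free structures are stationary however large their curvature is. One would therefore like to
bound $T$ from below using only the torsion $\tau$, or only $\tau$ and the Ricci curvature, and to
continue the flow as long as $\tau$ is bounded. Both statements are false, already for AC data.

\begin{thm}\label{sing}
For each integer $n\ge3$ there is a constant $C$ such that, for all sufficiently small $\de>0$, there is a
complete closed $\Sp(2)$-invariant $G_2$-structure $\vp_0$ on $M=\Lambda^2_-S^4$ with these properties.
\begin{enumerate}
\item[(a)] $\vp_0$ agrees with a Bryant--Salamon structure outside a compact set, and
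$|\Ric_{\vp_0}|\le C\de$.
\item[(b)] The solution of Theorem \ref{main} has $T=1$, and for $0\le t<1$
\[
C^{-1}\de^{-2/3}(1-t)^{-2n/3}\le\sup_M|\Rm|(t)\le C\de^{-2/3}(1-t)^{-2n/3}.
\]
\item[(c)] $|\tau|\le C\de^{1/3}$ on $M\times[0,1)$. In particular the scalar curvature is bounded.
\end{enumerate}
\end{thm}

Khan \cite[\S1.4]{Khan} raises the question of the dynamical stability of the Bryant--Salamon manifolds.
Let $C^j_\nu$ be the weighted norm $\sum_{i\le j}\sup(1+\rho)^{i-\nu}|\nabla^i\,\cdot\,|$, where $\rho$ is
a radius function.

\begin{cor}\label{unstable}
Fix a Bryant--Salamon structure on $\Lambda^2_-S^4$, an integer $j\ge0$ and a rate $\nu>-3$. The structure
has compactly supported exact perturbations, arbitrarily small in $C^j_\nu$, whose Laplacian flows become
singular in finite time.
\end{cor}

\subsection{Background and motivation}
Bryant \cite{Bryant} introduced \eqref{flow} as a way of deforming closed $G_2$-structures towards
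torsion-free ones. On compact manifolds, short-time existence was proved by Bryant--Xu \cite{BX}; see also
Xu--Ye \cite{XY}. Lotay--Wei proved derivative estimates and extension criteria \cite{LW}, and the stability
of torsion-free structures \cite{LW2}. Li--Li \cite{LL} recently obtained stability under $C^0$-small
perturbations. Their smoothing estimate corresponds to the case of Theorem \ref{rough} in which $M$ is compact
and $\sigma$ is torsion-free, with constants depending on $(M,\sigma)$. The closest work in the non-compact
case is \cite{Khan}, where the flow is constructed on an exhaustion of $M$ and the AC condition supplies the
weighted Hodge theory needed to pass to the limit.

Lotay and Wei \cite{LW} asked whether a flow on a compact manifold continues as long as its torsion is bounded.
Fine--Yao \cite{FY} proved this for flows coming from hypersymplectic $4$-manifolds, and He--Yan \cite{HY}
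proved pseudolocality under a torsion bound. Theorem \ref{sing} gives a negative answer to the complete
non-compact version of the question. Its singularities are of Type II, unlike the shrinking soliton of
Haskins--Nordstr\"om \cite{HN} on the same manifold. They are analogous to the mean curvature flows of
Vel\'azquez \cite{Vel}, some of which have bounded mean curvature by work of Stolarski \cite{Sto}. Related
examples are given in \cite{SS} for Lagrangian mean curvature flow and in \cite{OAI} for Ricci flow in high
dimensions.

\subsection{Strategy of the proofs}
\subsubsection{Existence}
After gauge fixing, the flow is the Hodge heat equation of a background metric with an \emph{exact}
nonlinearity $dN$. We solve the heat equation for $2$-forms with source $N$ on all of $M$ and then apply $d$.
No primitive has to be chosen, so no Hodge theory is needed. The contraction takes place in scale-invariant
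H\"older norms, following the treatment of rough data for Ricci flow by Simon \cite{Simon} and Koch--Lamm
\cite{KL}.

\subsubsection{Singularities}
We show that the $\Sp(2)$-invariant flow is governed by one scalar equation for a potential $u(\rho,t)$. Its
linearization at the torsion-free cone is the radial heat equation on $\R^3$. The Bryant--Salamon structure
of scale $\ell$ is a stationary solution which is close to a constant multiple of $\ell^3$ when $\rho\gg\ell$.
If $u$ follows a small caloric function $\de U$, the scale should therefore satisfy
$\ell(t)^3\simeq\de U(0,t)$. We take $U(0,t)$ to vanish to order $n$ at $t=1$. The torsion is then of size
$|\dot\ell|$ near the zero section, and this is bounded when $n\ge3$. As in \cite{Vel}, finitely many unstable
modes are removed by a topological argument. The region near the zero section is controlled by a single
barrier for $u_t$.

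\subsection{Outline of the paper}
Section \ref{prelim} fixes the gauge and the function spaces. Theorems \ref{main} and \ref{rough} are proved
in \S\ref{existence}. The scalar equation is derived in \S\ref{reduction}, and Theorem \ref{sing} and
Corollary \ref{unstable} are proved in \S\ref{singular}. The two appendices contain the linear estimates.

\subsection{Open questions and further directions}
Our examples are non-compact, so the question of Lotay and Wei remains open on compact manifolds. We do not
prove uniqueness for the solutions of Theorem \ref{rough} when the initial curvature is unbounded. It is also
natural to ask whether the Bryant--Salamon structure is stable at rates $\nu<-3$.

\section{Preliminaries}\label{prelim}

\subsection{Closed $G_2$-structures and Laplacian flow}
We use the conventions of \cite{Bryant}. The torsion of a closed $G_2$-structure is the $2$-form
$\tau=d^*\vp=-\star d\star\vp$. Thus $\Delta_\vp\vp=d\tau$, and the scalar curvature is $-\frac12|\tau|^2$.
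By \cite[\S2]{LW},
\begin{equation}\label{torsionRm}
|\nabla\vp|^2+|\tau|^2+|\nabla\tau|\le C|\Rm| .
\end{equation}
So $\Lambda=(|\Rm|^2+|\nabla\mathsf T|^2)^{1/2}$, where $\mathsf T=-\tau/2$ is the torsion tensor, is
comparable to $|\Rm|$. Along the flow one has the pointwise inequalities \cite[\S\S3--4]{LW}
\begin{equation}\label{Lambda}
|\dd_tg|\le C|\Rm|,\qquad \dd_t\Lambda^2\le\tr_g\nabla^2(\Lambda^2)+C\Lambda^3 .
\end{equation}

We use the following uniqueness theorem. It is \cite[Theorem 5.1]{Khan} for non-compact $M$, and is due to
\cite{BX,LW} for compact $M$.

\begin{thm}\label{unique}
Two solutions of \eqref{flow} on $M\times[0,T]$ with bounded curvature and the same complete initial value
coincide.
\end{thm}

\subsection{Laplacian--DeTurck flow}
Fix a closed $G_2$-structure $\bvp$. Let $\nabla,\star,d^*$, the Hodge Laplacian $\Delta$ and the type
projections $\pi_i$ be those of $\bvp$. For a $3$-form $\theta$, define a function $f$, a $1$-form $\xi$ and a
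vector field $V=V(\theta)$ by
\[
\pi_1\theta=f\bvp,\qquad \pi_7\theta=\star(\xi\wedge\bvp),\qquad
V\lrcorner\bvp=\tfrac73\nabla f\lrcorner\bvp+6\pi_7d\xi .
\]
This is a variant of the gauge of \cite{BX} which is linear in $\theta$.

\begin{lem}\label{gauge}
If $\theta$ is closed and pointwise small and $\vp=\bvp+\theta$, then
\[
\Delta_\vp\vp+\mathcal L_V\vp=-\Delta\theta+dN(\theta),\qquad
N(\theta)=\cA(\theta)\nabla\theta+\cB(\theta)\nabla\bvp .
\]
Here $\cA$ and $\cB$ are universal smooth functions of the values of $\bvp$ and $\theta$, and $\cA(0)=0$.
\end{lem}

\begin{proof}
Write $\equiv$ for equality up to terms of the form $N(\theta)$. The derivative of
$\vp\mapsto\star_\vp\vp$ at $\bvp$ is \cite{Bryant}
\[
\theta\mapsto\star\big(\tfrac43\pi_1+\pi_7-\pi_{27}\big)\theta
=\star\big(-\theta+\tfrac73f\bvp\big)+2\xi\wedge\bvp .
\]
The form $\tau_\vp=-\star_\vp d\star_\vp\vp$ is linear in $\nabla\vp$, with coefficients smooth in $\vp$.
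Since $\star(\omega\wedge\bvp)=3\pi_7\omega-\omega$ for $2$-forms $\omega$, we get
\[
\tau_\vp\equiv-d^*\theta+\tfrac73d^*(f\bvp)-2\star(d\xi\wedge\bvp)
\equiv-d^*\theta-\tfrac73\nabla f\lrcorner\bvp-6\pi_7d\xi+2d\xi .
\]
As $V\lrcorner\theta\equiv0$, this says $\tau_\vp+V\lrcorner\vp\equiv-d^*\theta+2d\xi$. Now apply $d$.
\end{proof}

\subsection{Function spaces}\label{spaces}
Call a complete metric \emph{regular} if $|\nabla^j\Rm|\le K_j<\infty$ for all $j\ge0$, with $K_j=10^{-2}$
for $j\le10$. Call $\bvp$ regular if its metric is regular and also $|\nabla^{j+1}\bvp|\le K_j$.

For a regular metric, $\exp_x$ is an immersion on the ball of radius $4$ in $T_xM$. In linear coordinates $z$
the pulled-back metric is uniformly Euclidean, and its $C^j$-norm is bounded in terms of $K_0,\dots,K_j$. We
make all local estimates on these balls, so the injectivity radius plays no role. In \S\ref{existence} and
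Appendix \ref{appA}, constants $C$ are absolute, while constants $C_j$ may depend on the $K_i$.

Let $T\le1$ and let $f$ be a tensor field on $M\times(0,T]$. Let $|f|_{j;x,t}$ be the parabolic H\"older norm
of order $j+\frac12$ of the components of $\exp_x^*f$ on $\{|z|\le\sqrt t\}\times[t/2,t]$, computed after
rescaling this cylinder to unit size. Let $X^j_p$ be the Banach space with norm
\[
\|f\|_{j,p}=\sup_{x\in M,\ 0<t\le T}t^{-p}|f|_{j;x,t}.
\]
Differentiation $X^{j+1}_p\to X^j_{p-1/2}$ and multiplication $X^j_p\times X^j_{p'}\to X^j_{p+p'}$ are
bounded, and $\|f\|_{j,p-1/2}\le\sqrt T\|f\|_{j,p}$. We write
\[
P_t=e^{-t\Delta},\qquad (\cS f)(t)=\int_0^tP_{t-s}f(s)\,ds .
\]
The properties of these operators that we need are collected in Lemma \ref{heat}.

\section{Short-time existence of Laplacian flow}\label{existence}

\subsection{Constructing a background}
\begin{lem}\label{background}
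For each $\ve>0$ there are $\ve_0>0$ and constants $K_j'$ such that the following holds. If $\sigma$ and
$\vp_0$ are as in Theorem \ref{rough} with $K=1$, then there is a complete closed $G_2$-structure $\bvp$
which satisfies, with respect to its own metric,
\[
|\vp_0-\bvp|\le\ve,\qquad |\nabla^j\Rm|+|\nabla^{j+1}\bvp|\le K_j'\quad(j\ge0).
\]
\end{lem}

\begin{proof}
By Shi's theorem \cite{Shi}, there is a Ricci flow starting at $g_\sigma$, defined for a uniform time, whose
curvature at time $s$ satisfies $|\nabla^j\Rm|\le C_js^{-j/2}$. Integrating in $s$ shows that the metric and
its connection change by bounded amounts. A fixed multiple $h$ of the final metric is therefore regular and
uniformly equivalent to $g_\sigma$, and $|\nabla^h\sigma|\le C$.

Put $\bvp=P_s\vp_0$, using the semigroup of $h$. By Lemma \ref{heat}, $\bvp$ is closed,
$|(\nabla^h)^j\bvp|\le C_js^{-j/2}$, and
\[
|\bvp-\sigma|\le|P_s(\vp_0-\sigma)|+|P_s\sigma-\sigma|\le C(\ve_0+\sqrt s).
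\]
Choose $s$ and $\ve_0$ small in terms of $\ve$. In $h$-orthonormal frames, $\bvp$ then takes values in a fixed
compact set of positive forms. So $g_{\bvp}$ is uniformly equivalent to $h$ and has bounded $h$-derivatives of
every order. The stated bounds follow.
\end{proof}

\subsection{Solving for the potential}
\begin{prop}\label{deturck}
There is an absolute $\ve>0$ such that the following holds with $T=\ve^4$. Let $\bvp$ be closed and regular,
and let $\theta_0$ be a closed $3$-form with $|\theta_0|\le\ve$. Then there is a family of closed forms
$\theta$, smooth on $M\times[0,T]$, with
\[
(\dd_t+\Delta)\theta=dN(\theta),\qquad\theta(0)=\theta_0,\qquad
|\theta|\le C\ve,\qquad|\nabla^j\theta|\le C_jt^{-j/2}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: contraction.} The form $\theta^0=P_t\theta_0$ is closed and $\|\theta^0\|_{1,0}\le C\ve$.
For a $2$-form $\beta$ with $\|\beta\|_{2,1/2}\le\ve$, put $\theta_\beta=\theta^0+d\beta$. Then
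$\|\theta_\beta\|_{1,0}\le C\ve$. Since $\cA(0)=0$,
\begin{align*}
\|N(\theta_\beta)\|_{0,-1/2}&\le C(\ve^2+\sqrt T),\\
\|N(\theta_\beta)-N(\theta_{\beta'})\|_{0,-1/2}&\le C(\ve+\sqrt T)\|\beta-\beta'\|_{2,1/2}.
\end{align*}
By Lemma \ref{heat}(d), $\beta\mapsto\cS N(\theta_\beta)$ is a contraction of the closed $\ve$-ball of
$X^2_{1/2}$ when $\ve$ is small. Let $\beta$ be its fixed point and $\theta=\theta_\beta$. Then $\theta$ is
closed and $(\dd_t+\Delta)\theta=dN(\theta)$.

\emph{Step 2: positive times.} We regard
\begin{equation}\label{betaeq}
(\dd_t+\Delta)\beta-\cA(\theta)\nabla d\beta=\cA(\theta)\nabla\theta^0+\cB(\theta)\nabla\bvp=:F
\end{equation}
as a linear system for $\beta$. It is strongly parabolic because $|\cA(\theta)|\le C\ve$. If $\theta\in X^j_0$,
then $F\in X^j_{-1/2}$. The interior Schauder estimates \cite{LSU} then give $\beta\in X^{j+2}_{1/2}$, so
$\theta\in X^{j+1}_0$. The derivative bounds follow by induction.

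\emph{Step 3: the initial time.} Let $\chi\in C_c^\infty(M)$ and $\zeta=\chi\beta$. By \eqref{betaeq} and
Lemma \ref{heat}(d),
\begin{equation}\label{zetaeq}
\zeta=\cS\big(\cA(\theta)\nabla d\zeta+F_\chi\big),
\end{equation}
where $F_\chi$ is $\chi F$ plus terms linear in $\beta$ and $\nabla\beta$ with coefficients in $X^0_0$.
Since $\theta^0$ is smooth up to $t=0$, we have $F_\chi\in X^0_0$. For small $\ve$, the right-hand side of
\eqref{zetaeq} is a contraction both of $X^2_{1/2}$ and of $X^2_1\subset X^2_{1/2}$. The two fixed points
agree, so $\zeta\in X^2_1$.

Hence $\dd_t\beta$ and $\nabla^2\beta$ are locally bounded up to $t=0$. By interpolation $\nabla\beta$, and
with it $\theta$, is locally Lipschitz on $M\times[0,T]$ for the parabolic distance. Now \eqref{betaeq} has
H\"older coefficients and zero initial data. Repeated use of local Schauder regularity up to the initial
time shows that $\beta$ is smooth on $M\times[0,T]$.
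\end{proof}

\subsection{Preservation of bounded curvature}
By Lemma \ref{gauge}, $\tilde\vp=\bvp+\theta$ solves
$\dd_t\tilde\vp=\Delta_{\tilde\vp}\tilde\vp+\mathcal L_V\tilde\vp$. Its metric $\tilde g$ is uniformly
equivalent to $g_{\bvp}$, the two connections differ by $O(t^{-1/2})$, and $|V|\le Ct^{-1/2}$. The last bound
is integrable and $g_{\bvp}$ is complete, so $-V$ generates diffeomorphisms $\Phi_t$ for $0\le t\le T$. Then
\begin{equation}\label{pullback}
\vp(t)=\Phi_t^*\tilde\vp(t)
\end{equation}
is a complete solution of \eqref{flow} with $\vp_0=\bvp+\theta_0$ and $|\nabla^j\Rm|\le C_jt^{-1-j/2}$.
The next lemma is modelled on B.-L. Chen's local curvature estimate for Ricci flow \cite{Chen}.

\begin{lem}\label{bounded}
If $\Lambda_0=\sup_M\Lambda(\cdot,0)<\infty$, then $\Lambda\le C(1+\Lambda_0)$ on $M\times[0,T]$.
\end{lem}

\begin{proof}
We work with $\tilde\vp$. Put $\mathcal D=\tr_{\tilde g}\tilde\nabla^2+V\cdot\nabla$. Then $\Lambda\le C/t$, and
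$(\dd_t-\mathcal D)\Lambda^2\le C\Lambda^3$ by \eqref{Lambda}. Suppose $\Lambda>R^2(1+\Lambda_0)$ somewhere,
with $R\ge1$. We claim that there is a point $(x_1,t_1)$ with
\[
Q:=\Lambda(x_1,t_1)>R^2(1+\Lambda_0),\qquad
\Lambda\le2Q\ \text{ on }B_{g_{\bvp}}(x_1,r)\times[0,t_1],\quad r=RQ^{-1/2}\le1 .
\]
Indeed, whenever the second condition fails, move to a point that violates it. The value of $\Lambda$ at least
doubles at each move, so the distances moved are summable. The points stay in a compact set, on which $\Lambda$
is bounded, and the process stops.

In the coordinates $z$ at $x_1$ we have $\mathcal D|z|^2\le C(1+rt^{-1/2})$ for $|z|\le r$. The maximum
principle on this ball gives
\[
e^{-2CQt}\Lambda^2\le\Lambda_0^2+4Q^2r^{-2}\big(|z|^2+Ct+2Cr\sqrt t\big).
\]
Evaluate at $z=0$ and $t=t_1\le C/Q$. This gives $Q^2\le C'(\Lambda_0^2+Q^2/R)\le2C'Q^2/R$ with $C'$ absolute,
which is impossible for $R>2C'$.
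\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{rough}}
For Theorem \ref{rough}, scale so that $K=1$. Apply Lemma \ref{background} with the absolute constant $\ve$ of
Proposition \ref{deturck}. A further scaling by an absolute factor makes $\bvp$ regular, with absolute bounds
$K_j$, and does not change $|\vp_0-\bvp|$. The solution \eqref{pullback} with $\theta_0=\vp_0-\bvp$ has the
required properties, by Lemma \ref{bounded}.

For Theorem \ref{main}, take $\sigma=\vp_0$, which is allowed by \eqref{torsionRm}. This gives a solution on
$[0,c/K]$ with $|\Rm|\le CK$. By Theorem \ref{unique}, solutions of bounded curvature agree on common
intervals, so there is a unique maximal one. Restarting the flow at a time $t<T$ shows that
$T-t\ge c/\sup_M|\Rm|(t)$. \qed

\section{The $\Sp(2)$-invariant flow}\label{reduction}

From now on $M=\Lambda^2_-S^4$, and we normalize time so that
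\begin{equation}\label{flow4}
\dd_t\vp=4\Delta_\vp\vp .
\end{equation}
If $\vp$ solves \eqref{flow4}, then $\vp/8$ solves \eqref{flow} on the same interval.

\subsection{Invariant closed $G_2$-structures}
We recall their description from \cite{CS}, in the notation of \cite[\S3]{HN} and \cite[\S2]{HJN}. The
complement of the zero section is $(0,\infty)\times\mathbb{CP}^3$. On $\mathbb{CP}^3$ there are no invariant
$1$-forms. The invariant $2$-forms are spanned by $\omega_1$ and $\omega_2$, and the invariant closed $3$-forms
by $\alpha=2d\omega_1=d\omega_2$. Positive functions $x(s),y(s)$ define
\begin{equation}\label{ansatz}
\vp=(x^2\omega_1+y^2\omega_2)\wedge ds+xy^2\alpha,\qquad g_\vp=ds^2+x^2g_1+y^2g_2,
\end{equation}
where $g_1$ and $g_2$ come from round metrics on the twistor fibre $S^2$ and on $S^4$. This form is closed if
and only if
\[
(xy^2)'=S:=y^2+\tfrac12x^2 .
\]
Its torsion is then $\tau=\tau_1\omega_1+\tau_2\omega_2$, where
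\begin{equation}\label{tau}
\tau_2=(y^2)'-x,\qquad \tau_1=-2x^2y^{-2}\tau_2,\qquad |\tau|=\mathrm{const}\cdot|\tau_2|/y^2 .
\end{equation}
A closed structure extends smoothly over the zero section $\{s=0\}$ exactly when $x$ is odd, $y$ is even and
$y(0)>0$.

By Theorem \ref{unique}, the flow of an invariant complete structure of bounded curvature stays invariant.
It keeps the form \eqref{ansatz}, because it stays closed and non-degeneracy prevents the three coefficients
from changing sign.

\subsection{Reduction to a scalar equation}
Define
\[
\rho=(xy^2)^{1/3},\qquad u=\frac13\int_0^s(y^2-x^2)\,ds .
\]
Then $\rho^2\rho'=S/3$, and the inequality of arithmetic and geometric means gives $\rho'\ge\frac12$. So
$\rho\in[0,\infty)$ is a coordinate. Put $v=u_\rho/\rho^2=(y^2-x^2)/S\in(-2,1)$. Then $1-v=3x^2/(2S)$ and
$1+v/2=3y^2/(2S)$, so that
\begin{equation}\label{phiv}
\vp=\rho^3\alpha+\rho^2d\rho\wedge\big(2(1-v)\omega_1+(2+v)\omega_2\big),\qquad
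y^2=\rho^2\Big(\frac{1+v/2}{1-v}\Big)^{1/3}.
\end{equation}
The function $\rho^3$ is odd in $s$ with positive derivative. Identifying two complete structures by means
of $\rho$ is therefore a diffeomorphism of all of $M$.

Introduce
\[
G(v)=v(1-v)^{-2/3}(1+v/2)^{-1/3},\qquad D(v)=(1-v)^{-2/3}(1+v/2)^{-4/3}.
\]
The map $G:(-2,1)\to\R$ is an increasing diffeomorphism. Differentiation and the inequality
$(1-v)(1+v/2)^2\le1$ give
\begin{equation}\label{GD}
D=(1-v)G',\qquad D\ge1,\qquad G'\ge\tfrac13,\qquad |G|\le\tfrac32D .
\end{equation}
Finally set
\[
\mu=\rho^4G(v)=\tfrac23y^2(y^2-x^2),\qquad k=\mu_\rho/\rho^2,\qquad \ell=\mu(0)^{1/4}.
\]
Thus $\ell$ is a constant multiple of the radius $y(0)$ of the zero section. Differentiating
$\frac32\mu=y^4-\rho^6/y^2$ in $s$ gives $\frac32\mu'=2S\tau_2$, that is,
\begin{equation}\label{ktau}
k=4\tau_2 .
\end{equation}
We regard functions of $\rho$ as radial functions on $\R^3$, and write
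$\Delta_0=\dd_\rho^2+2\rho^{-1}\dd_\rho$.

\begin{lem}\label{scalar}
Along \eqref{flow4}, with time derivatives taken at fixed $\rho$,
\begin{equation}\label{ueq}
u_t=(1-v)k=D(v)\Big(u_{\rho\rho}+\frac{2(1-v-v^2)}{\rho}u_\rho\Big).
\end{equation}
The deviation from the heat equation is
\begin{equation}\label{E}
E:=u_t-\Delta_0u=\Big(1-v-\frac1{G'(v)}\Big)k-2\rho v^2(1+v).
\end{equation}
The function $w=u_t$ satisfies
\begin{equation}\label{weq}
w_t=Lw:=D(v)\Big(w_{\rho\rho}+\frac B\rho w_\rho\Big),\qquad
B=2-4v-6v^2+\frac{kv}{(1+v/2)\rho D(v)} .
\end{equation}
\end{lem}

\begin{proof}
We have $\vp=d(p_1\omega_1+p_2\omega_2)$ with $p_1=\int_0^sx^2$ and $p_2=\int_0^sy^2$. At a fixed point of $M$,
\eqref{flow4} says that $\dd_tp_i-4\tau_i$ does not depend on $s$. It vanishes at $s=0$, so
$\dd_tp_i=4\tau_i$. Since $3u=p_2-p_1$ and $\rho^3=p_2+p_1/2$, at fixed $\rho$ we get
\[
u_t=\tfrac43\big((1-v)\tau_2-(1+v/2)\tau_1\big)=4(1-v)\tau_2=(1-v)k .
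\]
Next, $G/G'=v(1-v)(1+v/2)$, so the definition of $k$ reads
\begin{equation}\label{vrho}
k/G'=\rho^2v_\rho+4\rho v(1-v)(1+v/2)=\Delta_0u-2\rho v^2(1+v).
\end{equation}
This proves \eqref{ueq} and \eqref{E}. Finally $v_t=w_\rho/\rho^2$ and $k_t=\rho^{-2}(\rho^2G'w_\rho)_\rho$, so
\[
w_t=D\Big(\Delta_0w+\frac{G''}{G'}v_\rho w_\rho\Big)-\frac{k}{\rho^2}w_\rho,\qquad
\frac{G''}{G'}=\frac{1+3v/2}{(1-v)(1+v/2)} .
\]
Substituting $v_\rho$ from \eqref{vrho} gives \eqref{weq}.
\end{proof}

\subsection{The Bryant--Salamon structures}
By \eqref{tau} and \eqref{ktau}, the torsion-free structures are those with $\mu\equiv\ell^4$. These are the
complete AC structures $\vp^\ell$ of \cite{BS}. They are rescalings of one another, with
$|\Rm|\le C\ell^{-2}$. Their profiles are
\[
v^\ell=G^{-1}(\ell^4/\rho^4)\in(0,1),\qquad u^\ell(\rho)=\int_0^\rho r^2v^\ell(r)\,dr .
\]
Put $\kappa=u^1(\infty)>0$. Since $G'\ge\frac13$,
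\begin{equation}\label{uBS}
0\le\kappa\ell^3-u^\ell\le3\ell^4/\rho .
\end{equation}

\section{Singularities with bounded torsion}\label{singular}

\subsection{The initial data}
Fix $n\ge3$. For $0\le t<1$ put
\[
q=1-t,\qquad \la=\min\{1,q+\rho^2\}.
\]
In this section the constants $c,C$, and those implicit in $\simeq$ and $O(\cdot)$, depend only on $n$. There are
two further parameters. The first, $A\ge1$, will be fixed large in terms of $n$. The second, $\de>0$, is always
taken sufficiently small in terms of $n$ and $A$. In particular $C$ never depends on $A$.

Lemma \ref{profile} provides smooth functions $f_1,\dots,f_n$ supported in $(2,n+2)$, and a radial solution
$U$ of $U_t=\Delta_0U$. Its initial value $U_0$ equals $1$ on $[0,1]$ and $0$ on $[n+2,\infty)$, and
\begin{equation}\label{U}
U(0,t)\simeq q^n,\qquad|U|\le C\la^n,\qquad|U(\rho,t)-U(0,t)|\le C\rho^2\la^{n-1}.
\end{equation}
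Define $\ell_0$ by $\kappa\ell_0^3=\de$. For $a\in\R^n$ with $|a|\le\de^{9/8}$, take the initial potential
\begin{equation}\label{data}
u_a(\cdot,0)=\de U_0+e_a,\qquad e_a=(u^{\ell_0}-\de)+\sum_{j=1}^na_jf_j .
\end{equation}
By \eqref{uBS}, $|u^{\ell_0}-\de|\le C\de^{4/3}/\rho$ and $|e_a|\le C\de^{9/8}/\rho$.

The function $u_a(\cdot,0)-u^{\ell_0}$ vanishes for $\rho\le1$ and is constant for $\rho\ge n+2$. So the closed
$G_2$-structure $\vp_a(0)$ given by \eqref{phiv} satisfies
\begin{equation}\label{pert}
\vp_a(0)-\vp^{\ell_0}=d\big((u_a(\cdot,0)-u^{\ell_0})(\omega_2-2\omega_1)\big).
\end{equation}
This form is supported in $\{1\le\rho\le n+2\}$ and is $O(\de)$ in each $C^j$-norm. On that region
$\vp^{\ell_0}$ converges smoothly to the cone as $\de\to0$. Hence at $t=0$
\begin{equation}\label{initial}
|\Ric|+|k|\le C\de,\qquad|\Rm|\le C\ell_0^{-2},\qquad k=0\ \text{ unless }1\le\rho\le n+2 .
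\end{equation}
Let $\vp_a(t)$, $0\le t<T_a$, be the maximal solution of \eqref{flow4} given by Theorem \ref{main}. We often
omit the index $a$.

\begin{lem}\label{cont}
Fix $\de$ and $K$. Let $\Omega$ be the set of pairs $(a,t)$ with $t<\min\{1,T_a\}$ such that $\vp_a$ has
$|\Rm|\le K$ on $[0,t]$. On $\Omega$, the function $u_a(\cdot,t)$ is bounded, and the pair
$(\ell_a(t),k_a(\cdot,t))\in\R\times L^\infty$ depends continuously on $(a,t)$.
\end{lem}

\begin{proof}
In this proof only, constants may depend on $\de$ and $K$. By \eqref{Lambda}, the values of $x$, $y$ and $\rho$ at
a point of $M$ change by bounded factors. So $x,y\le C(1+\rho)$, and on $\{\rho\ge n+2\}$ the function $v$ stays
in a compact subset of $(-2,1)$. By \eqref{torsionRm}, \eqref{tau} and \eqref{ktau},
$|k|+|w|\le C(1+\rho^2)$. Thus $L$ has bounded coefficients on $\{\rho\ge n+2\}$, where $w$ vanishes initially.
Comparing $\pm w$ with $Ce^{Ct-\rho}+\gamma e^{Ct+\rho}$ and letting $\gamma\downarrow0$, we obtain
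\begin{equation}\label{decay}
|k|+|w|\le Ce^{-\rho}.
\end{equation}
In particular $u$ is bounded and uniformly Lipschitz in $t$.

The difference $u_a-u_{a'}$ vanishes at $\rho=0$, and tends to $0$ at infinity by \eqref{decay}. At an interior
spatial maximum the two values of $v$ agree, so its time derivative there is non-positive by \eqref{ueq}. The
maximum principle gives $|u_a-u_{a'}|\le C|a-a'|$. So $u_a(\cdot,t)\in L^\infty$ is continuous on $\Omega$.

The functions $k_a(\cdot,t)$ are uniformly Lipschitz on bounded intervals. Indeed $|k|$ is a constant multiple of
$y^2|\tau|$, and we have $|\nabla\tau|\le C$, $(y^2)'=x+k/4$ and $ds\le2\,d\rho$. By \eqref{decay} and the
Arzel\`a--Ascoli theorem, the pairs $(\ell,k)$ form a precompact set. The relations
$\mu=\ell^4+\int_0^\rho r^2k\,dr$ and $u=\int_0^\rho r^2G^{-1}(\mu/r^4)\,dr$ pass to limits, and they show that
$u$ determines $(\ell,k)$. Continuity follows.
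\end{proof}

\subsection{A priori estimates}
For $t<\min\{1,T_a\}$ define
\[
\cN_a(t)=\sup_{0\le t'\le t}\ \max\bigg\{\sup_{\rho}\frac{|k(\rho,t')|}{A\de\,\la(\rho,t')^{n-1}},\
\Big|\log\frac{\kappa\,\ell(t')^3}{\de\,U(0,t')}\Big|\bigg\}.
\]
This function is non-decreasing in $t$, and it is continuous on each set $\Omega$ of Lemma \ref{cont}. By
\eqref{initial}, $\cN_a(0)\le\frac12$ if $A$ is large.

\begin{lem}\label{apriori}
Suppose $\cN_a(t)\le2$, and write $\ell=\ell(t)$. Then at time $t$:
\begin{enumerate}
\item[(a)] $\ell\simeq(\de q^n)^{1/3}\le\de^{1/3}q$, \ $|\mu-\ell^4|\le A\de\la^{n-1}\rho^3$, \ and \
$|k|\le2\de^{1/2}(\rho+\ell)$.
\item[(b)] $|v-v^\ell|\le C\de^{1/2}(1-v^\ell)$. Consequently $|v|\le1$ and
\[
1-v\simeq\min\{1,\rho/\ell\}^6,\qquad D(v)\simeq\max\{1,\ell/\rho\}^4,\qquad y\simeq\rho+\ell .
\]
\item[(c)] $|E|\le C\de^{7/6}\la^{n+1/2}(1+\rho^{-5/2})$.
\item[(d)] $T_a\ge t+c\ell^2$ and $\sup_M|\Rm|\simeq\ell^{-2}$.
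\item[(e)] $|\tau|\le CA(\de^{1/3}q^{n/3-1}+\de)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first assertion follows from \eqref{U} and $n\ge3$. The second follows by integrating
$\mu_\rho=\rho^2k$. Since $\la^{n-1}\le C(q^{n/3}+\rho)$,
\begin{equation}\label{small}
A\de\la^{n-1}\le CA\de^{2/3}(\ell+\rho)\le\de^{1/2}(\ell+\rho),
\end{equation}
which gives the third.

(b) By (a) and \eqref{small},
\[
|G(v)-G(v^\ell)|\le\de^{1/2}(1+\ell/\rho)\le2\de^{1/2}\big(1+G(v^\ell)\big).
\]
By \eqref{GD}, the derivative of $\log(1-v)$ with respect to $G$ is $-1/D$, and $D\ge\frac25(1+|G|)$. Hence
$|\log(1-v)-\log(1-v^\ell)|\le C\de^{1/2}$, which is the first assertion. The others follow from
\eqref{phiv}, because $G\simeq D\simeq(1-v)^{-2/3}$ near $v=1$.

(c) From $|v|\le3|G(v)|$ and (a),
\begin{equation}\label{vbound}
|v|\le3\ell^4/\rho^4+3A\de\la^{n-1}/\rho .
\end{equation}
On $[-1,1)$ we have $1/G'=1+O(|v|)$. So \eqref{E} gives
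\[
|E|\le C(|v||k|+\rho v^2)\le C(\rho v^2+k^2/\rho)
\le C\rho\min\{1,\ell/\rho\}^8+CA^2\de^2\la^{2n-2}/\rho .
\]
The first term is at most $C\ell^{7/2}\rho^{-5/2}\le C\de^{7/6}\la^{7n/6}\rho^{-5/2}$. Both $7n/6$ and $2n-2$
are at least $n+\frac12$, and (c) follows.

(d) Let $\sigma$ be $\vp^\ell$, written in the coordinate $\rho$ of $\vp(t)$. It is a complete torsion-free
structure on $M$ with $|\Rm_\sigma|\le C\ell^{-2}$. The forms $\rho^2d\rho\wedge\omega_1$ and
$\rho^2d\rho\wedge\omega_2$ have $\sigma$-norms comparable to $(1-v^\ell)^{-1}$ and $1$. So \eqref{phiv} and (b)
give $|\vp(t)-\sigma|_\sigma\le C\de^{1/2}\le\ve_0$. Since $\vp(t)$ has bounded curvature, Theorems \ref{rough}
and \ref{unique} show that the flow continues to time $t+c\ell^2$, with $|\Rm|\le C/(t'-t)$ at times
$t'\in(t,t+c\ell^2]$.

The same applies at every earlier time, and there the scale is at least $c\ell$ by (a). Apply it at the time
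$t-c'\ell^2$, with $c'$ small, to get $|\Rm|(t)\le C\ell^{-2}$. If $t<c'\ell^2$, use instead \eqref{initial} and
Theorem \ref{main}. For the lower bound, note that the zero section is totally geodesic, since $y'(0)=0$, and
that it is a round sphere of radius comparable to $\ell$.

(e) By \eqref{tau}, \eqref{ktau} and (b),
$|\tau|\le CA\de\la^{n-1}(\rho+\ell)^{-2}\le CA\de(q^{n-1}\ell^{-2}+1)$. Now use (a).
\end{proof}

\subsection{Choosing the parameter}
Let $\chi$ be continuous and non-increasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For
$0\le t<1$ put
\[
F_a(\rho,t)=\chi(\cN_a(t))\,E_a(\rho,t)\quad\text{if }t<T_a,\qquad F_a(\rho,t)=0\quad\text{otherwise}.
\]
Then $F_a$ satisfies the bound of Lemma \ref{apriori}(c) everywhere. Let $J(e,F)\in\R^n$ be the vector
defined in \eqref{J}. It records the first $n$ Taylor coefficients in $t$, at $\rho=0$ and $t=1$, of the solution
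of the heat equation with initial value $e$ and source $F$.

\begin{lem}\label{choice}
There is $a$ with $|a|\le\de^{9/8}$ and $J(e_a,F_a)=0$.
\end{lem}

\begin{proof}
Fix $\rho>0$ and $t<1$. We first show that $F_a(\rho,t)$ is continuous in $a$. Let $t_a$ be the supremum of
the times $t'\le t$ with $t'<T_a$ and $\cN_a(t')\le2$. By Lemma \ref{apriori}(a) and (d), we have $t_a<T_a$, and
all pairs $(a,t')$ with $t'\le t_a$ lie in a single set $\Omega$ as in Lemma \ref{cont}. If $t_a<t$, then
$\cN_a(t_a)=2$.

Let $a_i\to a$ and $s_i=\min\{t_{a_i},t_a\}$. After passing to a subsequence, $s_i\to s$, and either $s_i=t$ for
all $i$ or $s_i<t$ for all $i$. In the first case $F_{a_i}(\rho,t)\to F_a(\rho,t)$ by Lemma \ref{cont} and
\eqref{E}. In the second case, one of $\cN_{a_i}(s_i)$ and $\cN_a(s_i)$ equals $2$ for each $i$. Both sequences
tend to $\cN_a(s)$, which is therefore $2$. By monotonicity and Lemma \ref{apriori}(c),
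$F_{a_i}(\rho,t)\to0=F_a(\rho,t)$. This proves continuity.

The linear map $\mathsf Ma=J(\sum a_jf_j,0)$ is invertible by Lemma \ref{profile}. The equation to be solved is
\[
a=-\mathsf M^{-1}J(u^{\ell_0}-\de,F_a).
\]
By Lemma \ref{jet} and dominated convergence, the right-hand side is continuous in $a$ and has norm at most
$C\de^{7/6}\le\de^{9/8}$. Brouwer's fixed point theorem gives a solution.
\end{proof}

\subsection{Improving the estimates}
\begin{prop}\label{improve}
Let $A$ be sufficiently large in terms of $n$, and let $a$ be as in Lemma \ref{choice}. If $\cN_a(t_*)\le1$, then
$\cN_a(t_*)\le\frac12$.
\end{prop}

\begin{proof}
We work on $[0,t_*]$, where $F_a=E$. The function $u$ is bounded. It is a smooth function of $(\rho^3,t)$, so it
is $C^2$ on $\R^3$. Duhamel's formula therefore applies to $u-\de U$, which has initial value $e_a$ and source
$F_a$. Since $J(e_a,F_a)=0$, Lemma \ref{jet} gives
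\begin{equation}\label{close}
|u-\de U|\le C\de^{9/8}\la^n\big(1+\sqrt\la/\rho\big).
\end{equation}

\emph{Step 1: the scale.} By Lemma \ref{apriori}(a) and $G'\ge\frac13$, we have
$|u-u^\ell|\le CA\de\la^{n-1}\rho^2$. Combine this with \eqref{uBS}, \eqref{U} and \eqref{close} at the point
$\rho=\de^{1/16}\sqrt q$, where $\la\simeq q$. The result is
\[
|\kappa\ell^3-\de U(0,t)|\le3\ell^4/\rho+CA\de q^{n-1}\rho^2+C\de^{17/16}q^n\le C\de^{17/16}q^n .
\]
So the logarithm in the definition of $\cN_a$ is $O(\de^{1/16})$. It remains to prove
\begin{equation}\label{goal}
|k|\le C\de\la^{n-1},
\end{equation}
since we may then take $A\ge2C$.

\emph{Step 2: the region $\rho^2\ge q/n$.} On the larger region $\mathcal R=\{\rho^2\ge q/(16n)\}$ we have
$\rho\ge\ell$ and $\sqrt\la\simeq\min\{1,\rho\}$. There $D\simeq1\simeq1-v$, and $|u|\le C\de\la^n$ by \eqref{U}
and \eqref{close}. Also $\ell^4/\rho^3\le C\de\la^{n-1}$ on $\mathcal R$. So \eqref{vbound} and \eqref{ueq} give
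\begin{equation}\label{crude}
|u_t|+|u_{\rho\rho}|+|u_\rho|/\rho\le CA\de\la^{n-1}\le\sqrt\la\qquad\text{on }\mathcal R .
\end{equation}

Let $(\rho_1,t_1)$ satisfy $\rho_1^2\ge(1-t_1)/n$, and put $r=\frac12\min\{1,\rho_1\}$. The cylinder
\[
|\rho-\rho_1|\le r,\qquad\max\{0,t_1-r^2\}\le t\le t_1
\]
lies in $\mathcal R$, and $\la\simeq r^2$ on it. By \eqref{crude} and interpolation, $v=u_\rho/\rho^2$ is
Lipschitz there for the parabolic distance, with constant $C/r$. Regard \eqref{ueq} as a linear equation for $u$
and rescale the cylinder to unit size. The equation is then uniformly parabolic, and the H\"older norms of its
coefficients are bounded independently of $A$. If the cylinder meets $t=0$, then $r\simeq1$, and the initial
value \eqref{data} is $O(\de)$ in $C^3$ on it. In either case the Schauder estimates give
$|w(\rho_1,t_1)|\le C\de r^{2n-2}$. This proves \eqref{goal} for $\rho^2\ge q/n$.

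\emph{Step 3: the region $\rho^2\le q/n$.} By Lemma \ref{apriori}(a) and (b), $\rho D\ge c(\rho+\ell)$, and the
coefficient in \eqref{weq} is
\[
B=2-4v^\ell-6(v^\ell)^2+O(\de^{1/2}).
\]
As $\rho/\ell$ runs from $0$ to $\infty$, $v^\ell$ decreases from $1$ to $0$. Put
$z=\rho/\big(z_0(\de q^n)^{1/3}\big)$. We can choose $z_0$ small and then $z_1$ large, depending only on $n$,
so that
\[
-9\le B\le3\ \text{ everywhere},\qquad B\le-6\ \text{ for }z\le2,\qquad B\ge1\ \text{ for }z\ge z_1 .
\]
Define
\[
\Psi(z)=\int_0^z\frac{\zeta^5\,d\zeta}{1+\zeta^9}\simeq\min\{1,z\}^6,\qquad
W=q^{n-1}\,\Psi(z)\Big(2-\frac{n\rho^2}q\Big).
\]
Since $z\Psi''/\Psi'=5-9z^9/(1+z^9)$, the bounds on $B$ give $z\Psi''+B\Psi'\le-\frac12\Psi'$ for all $z$. The
last factor of $W$ lies in $[1,2]$ and decreases in $\rho$. Hence
\[
\frac{LW}{Dq^{n-1}}\le-\frac{z\Psi'}{2\rho^2}-\frac{2n(1+B)}q\Psi\le-\frac{4n}q\Psi .
\]
For $z\ge z_1$ the last inequality holds because $B\ge1$. For $z\le z_1$ it holds because $z\Psi'\ge c\Psi$,
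$\rho^2\le C\de^{2/3}q$ and $B\ge-9$. On the other hand $z_t\ge0$, so $W_t\ge-(2n-1)q^{n-2}\Psi$. As $D\ge1$, we
conclude that
\[
W_t-LW>0\qquad\text{for }0<\rho^2\le q/n .
\]

The function $w$ is continuous and vanishes at $\rho=0$. In this region it also vanishes at $t=0$, by
\eqref{initial}. On the curve $\rho^2=q/n$ we have $z\ge1$, so $|w|\le C\de W$ there by Step 2. The operator $L$
has no zeroth-order term, and the maximum principle gives $|w|\le C\de W$ throughout the region. Finally
$\Psi(z)\simeq1-v$ by Lemma \ref{apriori}(b). Hence $|k|=|w|/(1-v)\le C\de q^{n-1}$, which completes the proof of
\eqref{goal}.
\end{proof}

\subsection{Proofs of Theorem \ref{sing} and Corollary \ref{unstable}}
Fix $A$ and $a$ as in Proposition \ref{improve}. The function $\cN_a$ is continuous and $\cN_a(0)\le\frac12$, so
$\cN_a\le\frac12$ on $[0,\min\{1,T_a\})$. Parts (a) and (d) of Lemma \ref{apriori} exclude $T_a<1$. They also give
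$\sup_M|\Rm|\simeq(\de q^n)^{-2/3}$, so $T_a=1$. Part (e) gives $|\tau|\le C\de^{1/3}$, because $n\ge3$. Together
with \eqref{pert} and \eqref{initial}, this proves Theorem \ref{sing} for $\vp_0=\vp_a(0)/8$.

For the corollary, multiply $\vp_a(0)$ by $\ell_0^{-3}$, so that $\vp^{\ell_0}$ becomes $\vp^1$. The perturbation
\eqref{pert} is now supported where $\rho\simeq\ell_0^{-1}$, and its $i$-th derivative is bounded by
$C_i\de\ell_0^i=C_i\kappa\ell_0^{3+i}$. Its $C^j_\nu$-norm is at most a constant times $\ell_0^{3+\nu}$, which
tends to $0$ with $\de$. The rescaled flow still becomes singular in finite time. \qed

\begin{rmk}
By Lemma \ref{apriori}(a), $\mu/\ell^4\to1$ as $t\to1$, uniformly for bounded $\rho/\ell$. So in the coordinate
$\rho/\ell$ the forms $\ell^{-3}\vp_a(t)$ converge locally uniformly to the Bryant--Salamon structure $\vp^1$.
\end{rmk}

\appendix

\section{Linear theory for the heat equation on forms}\label{appA}

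Let the metric be regular in the sense of \S\ref{spaces}. On a complete manifold the Hodge Laplacian is
essentially self-adjoint, and $P_t$ commutes with $d$ and $d^*$ on compactly supported forms. The Weitzenb\"ock
term is bounded, so the kernel of $P_t$ is dominated by $e^{Ct}$ times the scalar heat kernel; see \cite{Gun}.
Thus $P_t$ acts on bounded forms, with $\|P_t\omega\|_\infty\le e^{Ct}\|\omega\|_\infty$.

\begin{lem}\label{heat}
Let $\omega$ be a bounded smooth form and let $0<t\le T\le1$.
\begin{enumerate}
\item[(a)] $P_t\omega$ is smooth on $M\times[0,T]$, and $\|P_t\omega\|_{j,0}\le C_j\|\omega\|_\infty$. The
constant is absolute for $j\le2$.
\item[(b)] If $d\omega$ is bounded, then $dP_t\omega=P_td\omega$. The same holds for $d^*$.
\item[(c)] $\|P_t\omega-\omega\|_\infty\le C\sqrt t\,\|\nabla\omega\|_\infty$.
\item[(d)] For $p\in\{\frac12,1\}$ and $f\in X^0_{p-1}$, we have $(\dd_t+\Delta)\cS f=f$ and
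$\|\cS f\|_{2,p}\le C\|f\|_{0,p-1}$. If $\zeta\in X^2_{1/2}$ is supported in a fixed compact subset of $M$, then
$\zeta=\cS(\dd_t+\Delta)\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the sup bound and local parabolic regularity in the charts of \S\ref{spaces}.

For (b), use completeness to choose compactly supported cutoffs $\chi_i\uparrow1$ with $\|d\chi_i\|_\infty\to0$.
Then $dP_t(\chi_i\omega)=P_t(\chi_id\omega+d\chi_i\wedge\omega)$. By dominated convergence we may pass to the limit
in the sense of distributions. The proof for $d^*$ is the same.

For (c), part (b) gives $P_t\omega-\omega=-\int_0^t(dP_sd^*\omega+d^*P_sd\omega)\,ds$. By (a), the integrand is
bounded by $Cs^{-1/2}\|\nabla\omega\|_\infty$.

For (d), $\cS f$ solves the equation in the sense of distributions, and the sup bound gives
$|\cS f|\le Ct^p\|f\|_{0,p-1}$. Apply the interior Schauder estimate on $\{|z|\le2\sqrt t\}\times[t/4,t]$,
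rescaled to unit size. The H\"older norm of $f$ there is controlled by $t^{p-1}\|f\|_{0,p-1}$, because the charts
are related by local isometries. The last assertion is Duhamel's formula in $L^2$.
\end{proof}

\section{Estimates for the heat equation on $\R^3$}\label{appB}

Let $\Gamma(X,t)$ be the heat kernel of $\R^3$, extended by zero to $t\le0$, and let $H_t$ be the heat semigroup.
Write $\rho=|X|$ and $\la=\min\{1,1-t+\rho^2\}$. For radial functions $e$ on $\R^3$ and $F$ on
$\R^3\times[0,1)$, define $J(e,F)=(J_0,\dots,J_{n-1})$ by
\begin{equation}\label{J}
J_j=\int(\dd_t^j\Gamma)(X,1)\,e(X)\,dX+\int_0^1\!\!\int(\dd_t^j\Gamma)(X,1-s)\,F(X,s)\,dX\,ds .
\end{equation}
The next lemma uses the classical device of subtracting a Taylor polynomial from the fundamental solution.

\begin{lem}\label{jet}
Suppose $|e|\le1/\rho$ and $|F|\le\la^{n+1/2}(1+\rho^{-5/2})$. Then the integrands in \eqref{J} have integrable
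majorants independent of $e$ and $F$. If $J(e,F)=0$, then $Z=H_te+\int_0^tH_{t-s}F(s)\,ds$ satisfies
\[
|Z|\le C\la^n\big(1+\sqrt\la/\rho\big)\qquad(0\le t<1).
\]
\end{lem}

\begin{proof}
For $Y=(X,t)$, let $\|Y\|=(\rho^2+1-t)^{1/2}$ be the parabolic distance to $(0,1)$. Let $\mathsf m$ be the sum of
the measure $F\,dX\,dt$ and the measure $e\,dX$ on $\{t=0\}$. Then $Z(Y)=\int\Gamma(Y-Y')\,d\mathsf m(Y')$. The
shell $\|Y'\|\simeq r$ with $r\le\frac12$ has $|\mathsf m|$-measure at most $Cr^{2n+1}\cdot r^2\cdot r^{1/2}$.
Summing over dyadic shells, and using the bounds on $e$ and $F$ outside them, we get
\begin{equation}\label{moment}
\int\|Y'\|^{-3-2n}\,d|\mathsf m|(Y')\le C .
\end{equation}
A derivative of $\Gamma$ of parabolic order $i$, evaluated at $(0,1)-Y'$, is bounded by $C\|Y'\|^{-3-i}$. It has
Gaussian decay for large $|X'|$. This gives the majorants, for all derivatives of order at most $2n$.

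We also use the elementary bound
\begin{equation}\label{power}
H_s(\rho^{-p})\le C(s+\rho^2)^{-p/2}\qquad(0\le p<3).
\end{equation}
It gives $|Z|\le C(1+1/\rho)$, which proves the lemma when $\|Y\|\ge\frac14$.

Now let $\|Y\|\le\frac14$, so that $\la=\|Y\|^2$. Let $\Gamma_*(Y;Y')$ be the Taylor polynomial of
$\Gamma(Y-Y')$ in $Y$ at $(0,1)$, of parabolic degree $2n-1$. Then $P=\int\Gamma_*\,d\mathsf m(Y')$ is a radial
caloric polynomial, and $P(0,t)=\sum_jJ_j(t-1)^j/j!=0$. So $\Delta_0^jP=\dd_t^jP$ vanishes at $X=0$ for every $j$.
As $P$ is radial, $P=0$. Hence $Z=\int(\Gamma-\Gamma_*)\,d\mathsf m$.

Using Taylor's theorem for $\|Y'\|\ge2\|Y\|$, and estimating each term of $\Gamma_*$ otherwise, we find
\[
|\Gamma(Y-Y')-\Gamma_*(Y;Y')|\le C\|Y\|^{2n}\|Y'\|^{-3-2n}+\Gamma(Y-Y')\,\mathbf 1_{\{\|Y'\|\le2\|Y\|\}} .
\]
By \eqref{moment}, the first term contributes at most $C\la^n$. By \eqref{power}, the second contributes at most
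\[
C\la^{n+1/2}\int_0^\infty(s+\rho^2)^{-5/4}\,ds\le C\la^{n+1/2}/\rho .\qedhere
\]
\end{proof}

Fix smooth radial functions $f_0,\dots,f_n\ge0$, none identically zero. Take $f_0$ equal to $1$ on $[0,1]$ and
supported in $[0,2)$. For $j\ge1$, take $f_j$ supported in $(j+1,j+2)$.

\begin{lem}\label{profile}
The vectors $J(f_1,0),\dots,J(f_n,0)$ form a basis of $\R^n$. If $U_0=f_0+\sum_{j\ge1}c_jf_j$ is chosen with
$J(U_0,0)=0$, then $U=H_tU_0$ satisfies \eqref{U}.
\end{lem}

\begin{proof}
We use Laguerre's form of the rule of signs. Let $f\not\equiv0$ be continuous and compactly supported, with $m$
sign changes. Then $(H_tf)(0)$ has at most $m$ zeros in $t>0$, counted with multiplicity. To see this, note that
up to a positive factor it equals $\Theta(p)=\int f\rho^2e^{-p\rho^2}d\rho$, with $p=1/(4t)$. The claim is clear
for $m=0$. If $f$ changes sign at $\rho_*$, then $e^{-p\rho_*^2}(e^{p\rho_*^2}\Theta)'$ is the corresponding
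integral for $(\rho_*^2-\rho^2)f$, which has $m-1$ sign changes. Rolle's theorem completes the induction.

A non-zero combination of $f_1,\dots,f_n$ has at most $n-1$ sign changes. It cannot produce a zero of order $n$ at
$t=1$, and this proves the first assertion. The function $U_0$ has at most $n$ sign changes. So the zero of
$U(0,t)$ at $t=1$ has order exactly $n$, and there is no other zero. Since $U(0,0)=1$, we get
$U(0,t)\simeq(1-t)^n$ on $[0,1]$.

As in the previous proof, the Taylor expansion of $U$ at $(0,1)$ begins in parabolic degree $2n$. All derivatives
of $U$ are bounded, so $|U|\le C\la^n$ and $|\Delta_0U|\le C\la^{n-1}$. Integrating the last bound radially gives
$|U(\rho,t)-U(0,t)|\le C\rho^2\la^{n-1}$.
\end{proof}

\end{document}
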